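\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\L{\mathscr{L}}
\def\M{\mathscr{M}}
\def\F{\mathscr{F}}
\def\E{\mathscr{E}}
\def\D{\mathscr{D}}
\def\OO{\mathscr{O}}
\def\U{\mathrm{U}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\x{\mathbf{x}}
\def\Fb{\overline{\F}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\re}{Re}
\newcommand{\defeq}{\vcentcolon=}

\begin{document}

\title{Canonical models of unitary modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

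\begin{abstract}
We determine the canonical model of every unitary modular variety of sufficiently large dimension over an imaginary quadratic field other than $\Q(\sqrt{-1})$, $\Q(\sqrt{-2})$, $\Q(\sqrt{-3})$.
It is obtained from the toroidal compactification by contracting, at each cusp, an explicit abelian subvariety given by the reflections that fix the cusp.
The interior is left unchanged.
The bound on the dimension is independent of the field, the lattice and the group.
The main step, valid over all imaginary quadratic fields, is a nefness theorem for the reflective and cusp obstructions in weight $O(n^{23/24})$, where $n$ is the dimension.
The proof constructs a plurisubharmonic function and uses neither volume formulas nor the existence of cusp forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Modular varieties of large dimension tend to be of general type.
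This is due to Tai, Freitag and Mumford for $\mathcal{A}_g$, and to Gritsenko-Hulek-Sankaran \cite{GHS} and Ma \cite{Ma} in the orthogonal case.
For ball quotients, Behrens \cite{Behrens} analyzed the singularities and Maeda \cite{Maeda} estimated the obstruction coming from branch divisors.
Horinaga-Maeda-Yamauchi \cite{HMY} then proved that they are of general type in even dimension greater than $207$, over fields of odd discriminant less than $-3$.

For a variety of general type, the next task of the birational classification is to find its canonical model.
Shepherd-Barron \cite{SB} identified that of $\mathcal{A}_g$, $g\geq 12$, with the perfect cone compactification.
For a ball quotient by a neat group, the canonical divisor of the toroidal compactification is nef in dimension at least $3$ (Di Cerbo-Di Cerbo \cite{DD}) and ample in dimension at least $6$ (Bakker-Tsimerman \cite{BT}).
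The full unitary group of a lattice, however, usually contains reflections.
Volume estimates then count pluricanonical forms, but say nothing about their common zeros.
In this paper, we find the canonical model in the presence of reflections.

\subsection{Unitary modular varieties}
\label{subsection:setting}
Let $L$ be a Hermitian lattice of signature $(1,n)$, $n>2$, over the ring of integers $\OO_F$ of an imaginary quadratic field $F$.
A subgroup $\Gamma\subset\U(L)$ of finite index acts on the associated $n$-dimensional ball $\D$.
We write $\F\defeq\D/\Gamma$, and $\Fb$ for the toroidal compactification \cite{AMRT}.
Its canonical divisor is
\begin{equation}
\label{eq:K}
K_{\Fb}\sim_{\Q}\M(n+1)-\sum_I\Delta_I,\qquad \M(a)\defeq a\L-\sum_d\frac{d-1}{d}\,\overline{B_d}.
\end{equation}
Here $\L$ is the Hodge bundle, $\overline{B_d}$ is the closure of the branch divisor of index $d$, and $\Delta_I$ is the boundary divisor over the cusp $I$.

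The divisor $\Delta_I$ is a finite quotient of an abelian variety $A_I$, whose conormal bundle $\E_I$ is ample.
A \emph{mirror} $H\subset\D$ is the fixed hyperplane of a reflection in $\OO_F^{\times}\Gamma$, and $d_H$ denotes its branch index.
The mirrors through $I$, taken with multiplicities $d_H-1$, cut out a divisor $\Theta_I$ on $A_I$.
The normal direction of such a mirror is tangent to an elliptic curve $E_H\subset A_I$.
We put
\[
h_I(H)\defeq\frac{\Theta_I\cdot E_H}{\E_I\cdot E_H},\qquad
\nu_I\defeq\max\{1,\ \max_H h_I(H)\},\qquad
J_I\defeq\sum_{h_I(H)=\nu_I}E_H\ \subset A_I .
\]
If no mirror passes through $I$, then $\nu_I=1$ and $J_I=0$.
The ratio $h_I(H)$ plays the role of the Coxeter number in Looijenga's theory of anti-invariant theta functions \cite{Lo1}.

\subsection{Main results}
\begin{thm}[Theorem \ref{thm:model}, Corollary \ref{cor:canonical}]
\label{mainthm:model}
There is an absolute constant $n_0$ such that the following hold for all $F$, $L$ and $\Gamma$ with $n\geq n_0$.
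\begin{enumerate}
\item The $\Q$-divisor $P\defeq K_{\Fb}-\sum_I(\nu_I-1)\Delta_I$ is semiample and big, and $H^0(kP)=H^0(kK_{\Fb})$ for all sufficiently divisible $k$.
\item The resulting morphism $\Fb\to\F^{c}\defeq\Proj\bigoplus_kH^0(kK_{\Fb})$ is an open embedding on $\F$.
Its remaining fibers are the images in the $\Delta_I$ of the cosets of $J_I$.
\item If $F\neq\Q(\sqrt{-1}),\Q(\sqrt{-2}),\Q(\sqrt{-3})$, then $\F^c$ is the canonical model of $\F$.
\end{enumerate}
\end{thm}

Thus the canonical model lies between the toroidal and the Baily-Borel compactification.
It is a semi-toric compactification of the kind introduced by Looijenga \cite{Lo2}.
Odaka \cite{Odaka} characterized such compactifications as log minimal models of the pair formed with the branch and boundary divisors.
Theorem \ref{mainthm:model} singles out the one on which the canonical divisor itself is ample.
We deduce it from the following statement.

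\begin{thm}[Theorem \ref{thm:nef}]
\label{mainthm:nef}
There is an absolute constant $C$ such that, for all $F$, $L$ and $\Gamma$ with $n\geq C$, the $\Q$-divisor
\[\M(a)-\sum_I\nu_I\Delta_I\]
is nef for every rational $a\geq Cn^{23/24}$.
\end{thm}

The results of \cite{Maeda,HMY} concern the bigness of $\M(a)$, and they reach $a=1$.
Theorem \ref{mainthm:nef} needs a larger weight, but it controls every curve, including those through points where about $n^2$ mirrors meet.

\begin{rem}
Our constants are effective but very large, because Ramsey's theorem is used, and we do not compute them.
Over the three excluded fields, $\Fb$ can have non-canonical singularities; see \cite{Behrens,HM}.
When this happens, $\F^c$ is the ample model of $K_{\Fb}$, and we do not determine the canonical model of a resolution.
\end{rem}

\subsection{Application I: Minimality of the toroidal compactification}
\begin{cor}[Corollary \ref{cor:minimal}, Proposition \ref{prop:example}]
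Let $n\geq n_0$.
Then $K_{\Fb}$ is nef if and only if all $h_I(H)\leq1$, and ample if and only if all $h_I(H)<1$.
For the full unitary group of $\langle1\rangle\oplus\langle-1\rangle^{\oplus n}$ it is not nef, and $\Fb\to\F^c$ contracts a boundary divisor to a point.
\end{cor}

\subsection{Application II: Kodaira dimension}
In large dimension, the restrictions in \cite{HMY} on the parity of $n$ and of the discriminant disappear.
\begin{cor}[Corollary \ref{cor:canonical}]
If $n\geq n_0$ and $F\neq\Q(\sqrt{-1}),\Q(\sqrt{-2}),\Q(\sqrt{-3})$, then $\F$ is of general type and is embedded by a pluricanonical system.
\end{cor}

\subsection{Outline of the proof of Theorem \ref{mainthm:nef}}
We construct a semipositive singular metric from a $\Gamma$-invariant function with logarithmic poles along the mirrors.
Functions of this kind were used on embedded tubes and horoballs by Hwang-To \cite{HT} and Bakker-Tsimerman \cite{BT}.
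In our case the tubes around the mirrors overlap without bound, and we need two further ingredients.

The first is a counting inequality (Proposition \ref{prop:count}): if $k$ non-parallel mirrors near a point are non-orthogonal to a given one, then about $k^2$ mirrors are near that point.
Its proof combines Ramsey's theorem with the positivity of Gram matrices, as is done for equiangular lines in \cite{BDKS}.
The second is to let the width of the tubes depend on the point, through a maximization with a penalty term.
The first-order condition for the maximum supplies the positive curvature that absorbs the overlaps.

\subsection{Organization of the paper}
Section \ref{section:branch} counts mirrors near a point, and Section \ref{section:boundary} describes them near a cusp.
Section \ref{section:criterion} gives a criterion for nefness and defines the function to which it will be applied.
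Section \ref{section:curvature} estimates its curvature.
The main results are proved in Section \ref{section:conclusion}.

The letter $C$ denotes an absolute constant, and $C_\varepsilon$ a constant depending only on $\varepsilon$.
Both may change from line to line.

\section{Branch divisors}
\label{section:branch}
We may assume $\OO_F^\times\subset\Gamma$.
Let $(\ ,\ )$ be the \emph{negative} of the Hermitian form on $L\otimes_{\OO_F}\C$, linear in the first variable, so that $\D=\{[z]\mid(z,z)<0\}$.
A reflection in $\Gamma$ has the form
\[v\mapsto v-(1-\zeta)(v,e)e,\qquad (e,e)=1,\quad \zeta\in\OO_F^\times\setminus\{1\}.\]
We call $e$ a \emph{root}.
A mirror $H$ determines its root $e_H$ up to a complex number of modulus one.
We put $m_H\defeq d_H-1\leq5$.
Two roots or mirrors, possibly equal, are \emph{adjacent} if $(e,e')\neq0$ and \emph{parallel} if $|(e,e')|=1$.

For a vector $u$, let $P_u$ be the operator $v\mapsto(v,u)u$.
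Since $1-\zeta$ divides $6$, we have $6P_e\in\End(L)$ for every root $e$.
Taking traces of products gives
\begin{equation}
\label{eq:cyclic}
(e_1,e_2)(e_2,e_3)\cdots(e_k,e_1)\in6^{-k}\OO_F
\end{equation}
for any roots $e_i$.
In particular, adjacent roots satisfy $|(e,e')|\geq1/6$.

For $[z]\in\D$, let
\[R_u(z)\defeq\frac{|(z,u)|^2}{-(z,z)},\qquad R_H\defeq R_{e_H},\qquad N(\rho)\defeq\#\{H\mid R_H(z)\leq\rho\}.\]
The projection $u^\perp$ of $u$ to the positive definite space $z^\perp$ satisfies
\begin{equation}
\label{eq:proj}
(u^\perp,u^\perp)=(u,u)+R_u,\qquad |(u,v)-(u^\perp,v^\perp)|=\sqrt{R_uR_v}.
\end{equation}

\begin{lem}
\label{lem:psd}
For each $k$ there is $\rho>0$, depending only on $k$, such that any $k$ roots with $R_e(z)\leq\rho$ have a positive semidefinite Gram matrix.
\end{lem}
\begin{proof}
Each principal minor lies in $6^{-k}\Z$ by \eqref{eq:cyclic}.
By \eqref{eq:proj}, it is within $O_k(\rho)$ of the corresponding minor for the vectors $e^\perp$, which is non-negative.
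\end{proof}

Suppose that roots $e_0,e,e'$ have a positive semidefinite Gram matrix and that $(e,e_0)$ and $(e',e_0)$ are real and positive.
Only finitely many imaginary quadratic integers have modulus at most $6^3$.
Hence \eqref{eq:cyclic} shows that $(e,e')$ lies in a finite set $\cV\subset\C$ that is independent of $F$, $L$ and $\Gamma$.

A \emph{simplex} is a set of roots of reflections of order $2$ with all mutual inner products equal to $1/2$.
Its Gram matrix is positive definite, so it has at most $n$ elements.
The difference of two of its elements is again a root.

\begin{lem}
\label{lem:ramsey}
For each $q$ there is $k=k(q)$ with the following property.
Let $e_0,\dots,e_k$ be roots with a positive semidefinite Gram matrix, such that all $(e_i,e_0)>0$ and $e_1,\dots,e_k$ are pairwise non-parallel.
Then $q$ of $e_1,\dots,e_k$ form a simplex.
\end{lem}
\begin{proof}
Choose a reflection $\sigma_i\in\Gamma$ with root $e_i$, and let $r\geq q$ be large.
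By Ramsey's theorem, if $k$ is large, we may renumber so that $\sigma_1,\dots,\sigma_{2r}$ have the same eigenvalue $\zeta$ and $(e_i,e_j)=\gamma\in\cV$ for $1\leq i<j\leq2r$.
Note that $|\gamma|<1$.

Let $u$ be the average of $e_1,\dots,e_r$ and $u'$ that of $e_{r+1},\dots,e_{2r}$.
Then
\[(u,u)=(u',u')=\re\gamma+O(1/r),\qquad (u,u')=\gamma,\qquad (u,e_0)\geq1/6.\]
The Cauchy-Schwarz inequality gives $\max\{|\gamma|,1/36\}\leq\re\gamma+O(1/r)$.
Since $\cV$ is finite, $\gamma$ is real and positive if $r$ is large.

Thus $\omega\defeq1-(1-\zeta)\gamma$ is a proper convex combination of $1$ and $\zeta$.
It satisfies $|\omega|<1$ and lies in a fixed finite set.
By induction on $j$,
\[(\sigma_j\cdots\sigma_2e_1,\ e_l)=\gamma\,\omega^{j-1}\qquad(j<l\leq 2r).\]
These inner products of roots vanish or have modulus at least $1/6$.
For large $r$ this forces $\omega=0$, that is, $\zeta=-1$ and $\gamma=1/2$.
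\end{proof}

\begin{prop}
\label{prop:count}
There is an absolute constant $\rho_*>0$ with the following property.
Let $[z]\in\D$ and $0<\rho'\leq\rho\leq\rho_*$, and let $e_0$ be a root with $R_{e_0}\leq\rho_*$.
Let $\cS$ be a set of mirrors adjacent to $e_0$ with $R_H\leq\rho$, each parallel to at most $p$ members of $\cS$.
\begin{enumerate}
\item If $p=1$ and $|\cS|\geq C$, then suitable roots of at least $|\cS|/C$ members of $\cS$ form a simplex.
In particular, $|\cS|\leq Cn$ whenever $p=1$.
\item With $b\defeq p\rho/\rho'$, we have $|\cS|\leq C\bigl(b+\sqrt{bN(\rho')}\bigr)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $q$ such that every element of $\cV\setminus\{1/2\}$ has distance greater than $q^{-1/2}$ from $1/2$.
All Gram matrices below have size bounded in terms of $q$.
We choose $\rho_*$ so that Lemma \ref{lem:psd} applies to them.
Identify the members of $\cS$ with their roots, normalized by $(e,e_0)>0$.
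Put $k\defeq k(q+1)$.
We may assume $|\cS|\geq k^2p$.

A random $k$-tuple in $\cS$ is pairwise non-parallel with probability at least $1/2$.
By Lemma \ref{lem:ramsey}, a random $(q+1)$-tuple is therefore a simplex with probability at least $1/C$.
Hence there is a simplex $Q$ of size $q$ such that
\[\cS'\defeq\{v\in\cS\setminus Q\mid Q\cup\{v\}\text{ is a simplex}\}\]
has at least $|\cS|/C$ elements.

We claim that for each $v\in\cS'$, at most $Cp$ elements $v'\in\cS'$ have $(v,v')\neq1/2$.
Otherwise, Lemma \ref{lem:ramsey} gives a simplex $Q'\subset\cS'$ of size $q$ on which $(v,\cdot)$ has a constant value $\gamma\neq1/2$.
The averages $u,u'$ of $Q,Q'$ satisfy $(u-u',u-u')=1/q$.
Thus $|\gamma-1/2|=|(v,u'-u)|\leq q^{-1/2}$, against the choice of $q$.
This proves the claim, and (1) follows by choosing elements of $\cS'$ greedily.

For (2), normalize $(z,z)=-1$.
The numbers $(z,v)$, $v\in\cS'$, lie in a disc of radius $\sqrt\rho$.
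Cut it into at most $C\rho/\rho'$ cells of diameter at most $\sqrt{\rho'}$.
By the claim, at least
\[\frac{\rho'}{C\rho}|\cS'|^2-Cp|\cS'|\]
ordered pairs $(v,v')$ lie in a common cell and have inner product $1/2$.
Each gives a root $v-v'$ with $R_{v-v'}\leq\rho'$.
Suppose that a second such pair $(w,w')$ gives the same mirror.
Then $(w-w',v-v')\neq0$, so one of $w,w'$ has inner product different from $1/2$ with one of $v,v'$.
Moreover, $w$ and $w'$ determine each other, being exchanged by the reflection of order $2$ in $v-v'$.
By the claim again, each mirror arises from at most $Cp$ pairs.
Hence $|\cS'|^2\leq Cb\,(|\cS'|+N(\rho'))$, which implies (2).
\end{proof}

\section{Boundary divisors}
\label{section:boundary}
\subsection{Horoballs}
Call a vector $u$ \emph{integral} if $36\,cP_u\in\End(L)$ for some $c\in\C$ with $|c|=1$.
Taking the trace of $P_uP_{u'}$, we see that integral vectors satisfy
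\begin{equation}
\label{eq:gap}
(u,u')=0\quad\text{or}\quad|(u,u')|\geq1/36.
\end{equation}
The following vectors are integral:
\begin{itemize}
\item roots;
\item differences $e-e'$ of roots with $(e,e')=1$, because $P_{e-e'}=(P_e-P_{e'})^2$;
\item isotropic vectors $u$ such that the transvection $1+\sqrt{-1}P_u$ lies in $\Gamma$.
\end{itemize}

A cusp is an isotropic line $I$ defined over $F$.
It contains non-zero integral vectors of the third type.
Let $\xi=\xi_I$ be a shortest non-zero integral vector of $I$, and put
\[y_I\defeq1/R_\xi,\qquad y_*\defeq10^4,\qquad U_I\defeq\{y_I>y_*\}\subset\D,\qquad \rho_0\defeq\min\{\rho_*,1/(5y_*)\}.\]

\begin{lem}
\label{lem:horoball}
The horoballs $U_I$ are pairwise disjoint.
At a point of $U_I$, every root with $R_e\leq\rho_0$ is orthogonal to $I$.
At a point outside all $U_I$, distinct mirrors with $R_H\leq\rho_0$ are not parallel.
\end{lem}
\begin{proof}
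By \eqref{eq:proj}, we have $|(\xi_I,\xi_{I'})|<2/y_*$ on $U_I\cap U_{I'}$, and $|(e,\xi_I)|<(1+\sqrt2)/\sqrt{y_*}$ on $U_I$ if $R_e\leq1$.
Distinct isotropic lines are not orthogonal, so the first two assertions follow from \eqref{eq:gap}.
If $e\neq e'$ and $(e,e')=1$, then $e-e'$ is an integral vector spanning a cusp $I$.
Hence $1/y_I\leq R_{e-e'}\leq4\max\{R_e,R_{e'}\}$, which gives the last assertion.
\end{proof}

\subsection{Mirrors through a cusp}
Fix $I$ and an isotropic $\xi'$ with $(\xi',\xi)=1$.
We use the coordinates
\[z=\xi'+w-\tau\xi,\qquad w\in\{\xi,\xi'\}^\perp\cong I^\perp/I,\qquad y\defeq y_I=-(z,z)=2\re\tau-(w,w).\]
The stabilizer of $I$ acts on $I^\perp/I$ through a finite group.
So the mirrors through $I$ fall into finitely many \emph{classes} of parallel mirrors.
In a class $c$, fix a root $e_c$.
The mirrors of $c$ then have the roots $e_c+\bar\lambda\xi$, where $\lambda$ runs over a set $Z_c\subset\C$ containing $0$, and
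\[R_{e_c+\bar\lambda\xi}=|(z,e_c)+\lambda|^2/y.\]
Distinct points of $Z_c$ have distance at least $1$, by the choice of $\xi$.

Let $\Lambda_c\subset Z_c$ be the group of translations preserving $Z_c$.
It has rank $2$, because $\Gamma$ contains a lattice in the Heisenberg group of $I$.
The reflection attached to $\lambda\in Z_c$ acts on $Z_c$ as a rotation about $\lambda$ by a unit $\zeta_\lambda\neq1$.
Taking a commutator gives $(1-\zeta_0)(1-\zeta_\lambda)\lambda\in\Lambda_c$.
Since $\Lambda_c$ is stable under $\zeta_0$ and $\zeta_\lambda$, we obtain
\[\Lambda_c\subset Z_c\subset\tfrac1{36}\Lambda_c.\]
Let $1\leq b_c\leq b'_c$ be the successive minima of $\Lambda_c$.
Counting lattice points in a disc, the number $N_c(\rho)$ of mirrors in $c$ with $R_H\leq\rho$ satisfies
\begin{align}
N_c(\rho)&\leq C\Bigl(1+\frac{\sqrt{\rho y}}{b_c}\Bigr)\Bigl(1+\frac{\sqrt{\rho y}}{b'_c}\Bigr),\label{eq:upper}\\
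N_c(\rho)&\geq\frac{\rho y}{Cb_cb'_c}\qquad\text{if }\rho y\geq4b_c'^2.\label{eq:lower}
\end{align}

For very large $y$, every class has a mirror with $R_H\leq\rho_*$.
Hence Proposition \ref{prop:count} (1) applies to sets of classes.
In particular, each class is adjacent to at most $Cn$ classes, and
\[\mu_I\defeq\max_c\sum_{c'\text{ adjacent to }c}\frac1{b_{c'}b'_{c'}}\leq Cn.\]
We put $\mu_I\defeq0$ if there is no class.

\begin{lem}
\label{lem:crowded}
There is an absolute constant $C_1$ such that, if $1\leq\alpha\leq n$ and $\mu_I\geq C_1\alpha$, then there are at least $\alpha$ pairwise adjacent classes with $b'_c\leq n/\alpha$.
\end{lem}
\begin{proof}
Consider the sum attaining $\mu_I$.
Its terms are at most $1$, and those smaller than $\alpha/n$ contribute at most $C\alpha$.
So at least $(C_1-C)\alpha$ of its classes have $b_{c'}b'_{c'}\leq n/\alpha$.
Apply Proposition \ref{prop:count} (1) to them.
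\end{proof}

\subsection{The abelian variety $A_I$}
Let $\Gamma_I^u$ be the group of unipotent elements of $\Gamma$ fixing $I$.
Its center is generated by $1+\sqrt{-1}\,\ell P_\xi$, where $\ell=\ell_I\geq1$ by the choice of $\xi$.
Put $t\defeq\exp(-2\pi\tau/\ell)$, so that
\begin{equation}
\label{eq:t}
-\log|t|^2=\frac{2\pi}{\ell}\bigl(y+(w,w)\bigr).
\end{equation}
The quotient $U_I/\Gamma_I^u$ is a punctured disc bundle in $\E_I^{-1}$ over $A_I$, with base coordinate $w$ and fiber coordinate $t$.
Near $\Delta_I$, the variety $\Fb$ is the quotient of the full disc bundle by a finite group acting faithfully on $A_I$.
In this chart $\Delta_I$ pulls back to $\{t=0\}$, the bundle $\L$ is generated by $z$, and $\sum\frac{d-1}{d}\overline{B_d}$ pulls back to the inverse image of $\Theta_I$.

Write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.
Let $\delta_c\leq C/(b_cb'_c)$ be the number of points of $Z_c$ per unit area, counted with the multiplicities $m_H$.
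The translation invariant forms representing $\E_I$ and $\Theta_I$ are
\[\frac{2\pi}{\ell}\,dd^c(w,w)\qquad\text{and}\qquad\frac{2\pi}{\ell}\,dd^c(S_Iw,w),\qquad S_I\defeq\frac{\ell}{2}\sum_c\delta_cP_{e_c}.\]
The first comes from \eqref{eq:t}.
The second is the average of the translates of $\Theta_I$.

\begin{lem}
\label{lem:boundary}
The number $\nu_I$ is the least $\nu\geq1$ for which $\nu\E_I-\Theta_I$ is nef.
A curve in $A_I$ has degree zero on $\nu_I\E_I-\Theta_I$ if and only if it lies in a coset of $J_I$.
Moreover, $\nu_I/\ell\leq1+C\mu_I$.
\end{lem}
\begin{proof}
Let $\sigma$ be the linear part of a reflection in a mirror $H\in c$.
The image of the endomorphism $1-\sigma$ of $A_I$ is the elliptic curve $E_H$, with tangent line $\C e_c$.
Since $S_I$ commutes with $\sigma$, the vector $e_c$ is an eigenvector of $S_I$, and its eigenvalue is $h_I(H)$.
The $e_c$ span the image of $S_I$.
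Hence $\nu_I$ is the least $\nu\geq1$ with $\nu-S_I\geq0$, and the kernel of $\nu_I-S_I$ is the tangent space of $J_I$.
This proves the first two assertions.
The non-zero eigenvalues of $\sum_c\delta_cP_{e_c}$ are those of the matrix $\bigl(\delta_{c'}(e_{c'},e_c)\bigr)_{c,c'}$, whose absolute row sums are at most $C\mu_I$.
This proves the last one.
\end{proof}

\section{Reflective obstructions}
\label{section:criterion}
\begin{prop}
\label{prop:criterion}
Let $a>0$ be rational.
Then $\M(a)-\sum_I\nu_I\Delta_I$ is nef if there is a $\Gamma$-invariant function $\Psi$ on the complement of the mirrors with the following properties.
\begin{enumerate}
\item[(a)] Near any $z_0\in\D$, the function $\Psi-\sum_{H\ni z_0}m_H\log R_H$ extends continuously.
\item[(b)] The function $\Psi-a\log(-(z,z))$ is plurisubharmonic.
\item[(c)] For every cusp $I$ and every bounded open set $\Omega\subset I^\perp/I$, the function
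\[\Psi-\sum_Hm_H\log|(z,e_H)|^2+\frac{2\pi\nu_I}{\ell_I}\,y\]
is bounded above for $w\in\Omega$ and $y$ large.
Here $H$ runs over the finitely many mirrors through $I$ that meet $\{w\in\Omega\}$.
\end{enumerate}
\end{prop}
\begin{proof}
The functions
\begin{align*}
&\Psi-a\log(-(z,z))-\sum_{H\ni z_0}m_H\log|(z,e_H)|^2,\\
&\Psi-a\log y-\sum_Hm_H\log|(z,e_H)|^2-\nu_I\log|t|^2
\end{align*}
are the local weights, in the interior and boundary charts, of a metric on $\M(a)-\sum\nu_I\Delta_I$.
By (a) and (b), they are continuous and plurisubharmonic away from the boundary, including along the mirrors.
By (c) and \eqref{eq:t}, the second is bounded above near $t=0$, so it extends plurisubharmonically.
Pull this metric back to the smooth toroidal compactification of a neat subgroup.
It has semipositive curvature, and its weights are finite outside the boundary.
Hence the degree on any curve not contained in the boundary is non-negative.
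On $A_I$, our divisor is numerically $\nu_I\E_I-\Theta_I$, which is nef by Lemma \ref{lem:boundary}.
\end{proof}

We now define $\Psi$.
From here on, $n$ is larger than a suitable absolute constant.
Put
\[\kappa\defeq7/4,\qquad\alpha\defeq n^{23/24},\qquad\beta\defeq n^{1/8},\qquad s_0\defeq n^{5/12}.\]
These exponents are chosen so that
\begin{equation}
\label{eq:exponents}
\beta s_0^2=\alpha,\qquad n^2s_0^{1-2\kappa}=\alpha,\qquad ns_0^{1-\kappa}\leq\alpha,\qquad\beta\alpha^2=n^{2+1/24}.
\end{equation}
Let
\[f(x)\defeq-\int_x^\infty\frac{du}{u(1+u)^{\kappa}}<0.\]
The function $f(x)-\log x$ is smooth at $0$ and bounded above.
Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\rho_0/2]$ and to $0$ on $[\rho_0,\infty)$.
Define
\[\Phi(s,z)\defeq\sum_Hm_H\,\chi(R_H)f(sR_H)-\beta s^2,\qquad\varphi(z)\defeq\max_{s\geq s_0}\Phi(s,z).\]
The sum is locally finite.

Call a cusp $I$ \emph{crowded} if $\mu_I\geq C_1\alpha$.
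Put $\epsilon_I\defeq1$ in this case and $\epsilon_I\defeq0$ otherwise.
Let $y_1\defeq8(n/\alpha)^2/\rho_0=8n^{1/12}/\rho_0$.
Fix a smooth function $\eta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.
Define $\psi\defeq0$ outside the horoballs, and
\[\psi\defeq-\alpha\,\eta(y/y_*)\,(y+\sqrt y)-\epsilon_I\mu_I\,\eta(y/y_1)\,y\qquad\text{on }U_I.\]
We shall take $\Psi\defeq\varphi+M\psi$, where $M$ is a large absolute constant.

\begin{lem}
\label{lem:ac}
If $M$ is large enough, then $\Psi$ satisfies \emph{(a)} and \emph{(c)}.
\end{lem}
\begin{proof}
Near $z_0$, the function $\Phi-\sum_{H\ni z_0}m_H\log R_H$ is continuous in $(s,z)$ and tends to $-\infty$ with $s\to\infty$, locally uniformly in $z$.
As $\psi$ is smooth, (a) follows.

In the situation of (c), use $f(sR_H)\leq\log(s|(z,e_H)|^2)+C$ for the mirrors listed there and $f<0$ for the others.
This shows that $\varphi-\sum m_H\log|(z,e_H)|^2$ is bounded above.
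For large $y$ we have $\psi\leq-(\alpha+\epsilon_I\mu_I)y\leq-(1+\mu_I)y/C$.
Now (c) follows from the last assertion of Lemma \ref{lem:boundary}.
\end{proof}

\section{Curvature estimation}
\label{section:curvature}
It remains to verify (b) with $a=C\alpha$.
Fix a point $[z]$ on no mirror and a value $s\geq s_0$ with $\varphi(z)=\Phi(s,z)$.
If $[z]\in U_I$, put $y\defeq y_I(z)$ and $\mu\defeq\mu_I$.
If $[z]$ lies in no horoball, put $y\defeq1$ and $\mu\defeq0$.
Let $\mu'\defeq\mu$ if $s\geq\alpha$ and $\mu'\defeq0$ otherwise.

Call a mirror \emph{inner} if $R_H\leq\rho_0/2$.
For inner mirrors let $c_H\defeq\kappa m_Hs(1+sR_H)^{-\kappa-1}$.
We put
\[\Pi\defeq\beta s^2,\qquad W\defeq\sum_Hm_H(1+sR_H)^{-\kappa},\qquad T\defeq s^{-\kappa}N(\rho_0),\qquad G\defeq\max_H\sum_{H'\text{ adjacent to }H}c_{H'},\]
where $H$ and $H'$ run over the inner mirrors.
The derivative
\[s\,\partial_s\Phi=\sum_Hm_H\chi(R_H)(1+sR_H)^{-\kappa}-2\Pi\]
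is non-positive, and it vanishes if $s>s_0$.
Hence
\begin{equation}
\label{eq:stationary}
W\leq2\Pi,\qquad\text{and}\qquad W\geq2\Pi-CT\quad\text{if }s>s_0.
\end{equation}
In particular,
\begin{equation}
\label{eq:N}
N(\rho)\leq2(1+s\rho)^\kappa\,\Pi\qquad(\rho\leq\rho_0/2).
\end{equation}

\subsection{The error terms}
\begin{lem}
\label{lem:T}
If $n\geq C_\varepsilon$, then $T\leq\varepsilon\Pi+C_\varepsilon\alpha\sqrt y$.
\end{lem}
\begin{proof}
Let $\rho_1\leq\rho_0/2$ be small in terms of $\varepsilon$.
We may assume $s\rho_1\geq1$.
If $[z]$ is in a horoball, call a class \emph{dense} if $\rho_1y\geq4b_c'^2$.
For a dense class, \eqref{eq:upper} and \eqref{eq:lower} give $N_c(\rho_0)\leq C\rho_1^{-1}N_c(\rho_1)$.
By \eqref{eq:N}, the dense classes contribute at most $C\rho_1^{\kappa-1}\Pi\leq\varepsilon\Pi/2$ to $T$.

Let $N'$ be the number of the remaining mirrors with $R_H\leq\rho_0$.
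By Lemma \ref{lem:horoball} and \eqref{eq:upper}, each is parallel to at most $p\defeq C_\varepsilon\sqrt y$ of them.
A maximal pairwise orthogonal family among them has at most $n$ members, so one member is adjacent to at least $N'/n$ of them.
Proposition \ref{prop:count} (2) with $\rho'=1/s$, together with \eqref{eq:N}, gives $N'\leq Cn(ps+\sqrt{ps\Pi})$.
Therefore
\[s^{-\kappa}N'\leq\frac\varepsilon2\Pi+C_\varepsilon\,p\,(ns^{1-\kappa}+n^2s^{1-2\kappa}),\]
and we conclude by \eqref{eq:exponents}.
\end{proof}

\begin{lem}
\label{lem:G}
If $n\geq C_\varepsilon$, then $G\leq\varepsilon\Pi+C_\varepsilon(\alpha+\mu')y$.
\end{lem}
\begin{proof}
For $j\geq0$ let $r_j\defeq\min\{2^j/s,\rho_0/2\}$.
Let $D_j$ be the largest number of mirrors with $R_{H'}\leq r_j$ that are adjacent to one inner mirror.
Then
\[G\leq Cs\sum_{j\geq0}2^{-j(\kappa+1)}D_j.\]

First let $s<\alpha$.
By \eqref{eq:upper}, Proposition \ref{prop:count} (2) applies with $\rho=\rho'=r_j$ and $p=C2^j(1+y/s)$.
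Since also $D_j\leq N(r_j)$, we obtain $D_j\leq C\sqrt{pN(r_j)}$.
By \eqref{eq:N},
\[G\leq C\sqrt{(s^2+sy)\Pi}\leq\frac\varepsilon2\Pi+C_\varepsilon\Bigl(\frac\Pi\beta+\alpha y\Bigr).\]
This suffices, since $\beta\to\infty$ with $n$.

Now let $s\geq\alpha$.
We have $D_j\leq C(n+n\sqrt{r_jy}+\mu r_jy)$.
In a horoball, this follows by summing \eqref{eq:upper} over at most $Cn$ adjacent classes.
Elsewhere it follows from Proposition \ref{prop:count} (1).
Hence
\[G\leq C(ns+n\sqrt{sy}+\mu y)\leq C\Bigl(\frac{n^2s}\alpha+\alpha y+\mu y\Bigr).\]
Finally, $n^2s/\alpha\leq n^2\Pi/(\beta\alpha^2)=n^{-1/24}\Pi$.
\end{proof}

\begin{lem}
\label{lem:Pi}
If $[z]\in U_I$ with $I$ crowded and $y\geq y_1$, then $\Pi\geq n^{5/4}$.
\end{lem}
\begin{proof}
By \eqref{eq:lower}, each class given by Lemma \ref{lem:crowded} contains an inner mirror.
Choose one from each.
Proposition \ref{prop:count} (2) with $p=1$ and $\rho'=1/s$ gives $\alpha\leq C(s+\sqrt{s\Pi})$.
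If $\Pi<n^{5/4}$, then $s<n^{9/16}$, and so $n^{23/24}\leq Cn^{29/32}$.
This is false for large $n$.
\end{proof}

\subsection{The Levi form}
Normalize $(z,z)=-1$ and take $v\in z^\perp$ with $(v,v)=1$.
In this subsection, $t$ is the parameter of the disc $z_t\defeq z+tv$, and $\partial\bar\partial$ means $\partial^2/\partial t\partial\bar t$ at $t=0$.
Consider the vectors
\[\x\defeq\bigl(\sqrt{c_H}\,(z,e_H)\bigr)_H,\qquad\x'\defeq\bigl(\sqrt{c_H}\,(v,e_H)\bigr)_H\]
indexed by the inner mirrors.
We have $\|\x\|^2=\sum c_HR_H\leq\kappa W$.

\begin{lem}
\label{lem:lambda}
There is $\lambda\in\C$ with $|\lambda|\leq1$ and $\|\x'-\lambda\x\|^2\leq G(1-|\lambda|^2)$.
If $[z]\in U_I$, we may take $\lambda=(v,\xi)/(z,\xi)$.
\end{lem}
\begin{proof}
For $\mathbf{a}=(a_H)$, put $u\defeq\sum a_H\sqrt{c_H}\,e_H$.
Since $|(e_H,e_{H'})|\leq1$ and
\[2|a_Ha_{H'}|\sqrt{c_Hc_{H'}}\leq|a_H|^2c_{H'}+|a_{H'}|^2c_H,\]
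we have $(u,u)\leq G\|\mathbf a\|^2$.
With $\langle\ ,\ \rangle$ the standard inner product, \eqref{eq:proj} gives
\[|\langle\x',\mathbf a\rangle|^2=|(v,u)|^2\leq(u,u)+|(z,u)|^2\leq G\|\mathbf a\|^2+|\langle\x,\mathbf a\rangle|^2.\]
By duality, $\x'=\sqrt G\,\mathbf b+\lambda\x$ with $\|\mathbf b\|^2+|\lambda|^2\leq1$.
This is the first assertion.

In $U_I$, with the stated $\lambda$, both $u$ and $v'\defeq v-\lambda z$ lie in the positive semidefinite space $I^\perp$, and $(v',v')=1-|\lambda|^2$.
So $|\langle\x'-\lambda\x,\mathbf a\rangle|^2=|(v',u)|^2\leq(1-|\lambda|^2)G\|\mathbf a\|^2$.
\end{proof}

In a horoball we always use this particular $\lambda$.

\begin{prop}
\label{prop:levi}
There is a smooth function $g(t)\leq\varphi(z_t)$ near $t=0$ with $g(0)=\varphi(z)$ and
\begin{equation}
\label{eq:levi}
\partial\bar\partial g\geq\frac\Pi{32}-C\alpha\sqrt y-C(\alpha+\mu')\,y\,(1-|\lambda|^2).
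\end{equation}
\end{prop}
\begin{proof}
Let $\theta\defeq1/2$ if $s>s_0$, and $\theta\defeq0$ if $s=s_0$.
Put
\[s(t)\defeq s\,|\exp(-\theta\lambda t)|^2,\qquad g(t)\defeq\Phi(s(t),z_t).\]
Then $s(t)\geq s_0$ near $0$, so $g(t)\leq\varphi(z_t)$.
We have $R_H(z_t)=|(z,e_H)+t(v,e_H)|^2/(1-|t|^2)$.
Hence $l(t)\defeq\log(s(t)R_H(z_t))$ satisfies
\[\partial l=\frac{(v,e_H)}{(z,e_H)}-\theta\lambda,\qquad\partial\bar\partial l=1.\]
The first two derivatives of $f(\exp l)$ with respect to $l$ are $(1+sR_H)^{-\kappa}$ and $-\kappa sR_H(1+sR_H)^{-\kappa-1}$.
A mirror with $\rho_0/2<R_H\leq\rho_0$ contributes $O(s^{-\kappa})$ to $\partial\bar\partial g$, because $|(v,e_H)|^2\leq1+R_H$.
Summing up,
\begin{equation}
\label{eq:main}
\partial\bar\partial g\geq W-\|\x'-\theta\lambda\x\|^2-4\theta^2\Pi-CT.
\end{equation}
Put $G'\defeq G(1-|\lambda|^2)$.
By Lemma \ref{lem:lambda},
\[\|\x'-\theta\lambda\x\|^2\leq\bigl(\sqrt{G'}+(1-\theta)\sqrt{\kappa W}\bigr)^2\leq15G'+\frac{15}{8}(1-\theta)^2W.\]
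If $\theta=1/2$, then \eqref{eq:main} and \eqref{eq:stationary} give
\[\partial\bar\partial g\geq\frac{17}{32}W-\Pi-15G'-CT\geq\frac\Pi{16}-15G'-CT.\]
If $\theta=0$, then $W\leq2\Pi=2\alpha$, so the last lower bound holds after subtracting $C\alpha$.
Now apply Lemmas \ref{lem:T} and \ref{lem:G} with a small absolute $\varepsilon$.
\end{proof}

\begin{prop}
\label{prop:b}
For a sufficiently large absolute constant $M$ and all large $n$, the function $\Psi=\varphi+M\psi$ satisfies \emph{(b)} for $a\geq C\alpha$.
\end{prop}
\begin{proof}
We claim that $\partial\bar\partial(g+M\psi(z_t))\geq-C\alpha$.
Outside the horoballs, this is \eqref{eq:levi}.
In $U_I$ we have $y(z_t)=y(1-|t|^2)/|1+\lambda t|^2$.
Hence, for a smooth function $k$,
\[\partial\bar\partial\bigl(-k(y(z_t))\bigr)=k'(y)\,y\,(1-|\lambda|^2)-k''(y)\,y^2|\lambda|^2.\]

The first summand of $M\psi$ therefore contributes at least $M\alpha\bigl(y(1-|\lambda|^2)+\sqrt y/4\bigr)$ if $y\geq2y_*$, and $O(M\alpha)$ if $y\leq2y_*$.
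For large $M$, it cancels the terms of \eqref{eq:levi} containing $\alpha$, up to an error $O(M\alpha)$.
If $I$ is not crowded, then $\mu'\leq C_1\alpha$, and the claim follows.

Let $I$ be crowded.
If $y\geq2y_1$, the second summand of $M\psi$ contributes $M\mu y(1-|\lambda|^2)$, which cancels the term containing $\mu'$.
If $y\leq2y_1$, then $\mu y\leq Cn^{13/12}$, and two terms remain.
\begin{itemize}
\item The term containing $\mu'$ vanishes unless $s\geq\alpha$, and in that case $\Pi\geq\beta\alpha^2\geq n^2$.
\item The second summand of $M\psi$ contributes $O(M\mu y)$.
This vanishes unless $y\geq y_1$, and in that case $\Pi\geq n^{5/4}$ by Lemma \ref{lem:Pi}.
\end{itemize}
Both are absorbed by $\Pi/32$ for large $n$.
This proves the claim.

Since $\partial\bar\partial(-\log(-(z_t,z_t)))=1$, we have shown the following for $a\geq C\alpha$.
On every complex line and at every point off the mirrors, the continuous function $\Psi-a\log(-(z,z))$ is touched from below by a smooth function with non-negative Laplacian at that point.
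Such a function is subharmonic: after adding $\varepsilon|t|^2$ and subtracting a harmonic function, it has no local maximum.
This proves (b).
\end{proof}

\section{Conclusion}
\label{section:conclusion}
\subsection{Main results}
\begin{thm}
\label{thm:nef}
If $n\geq C$ and $a\geq Cn^{23/24}$ is rational, then $\M(a)-\sum_I\nu_I\Delta_I$ is nef.
\end{thm}
\begin{proof}
Lemma \ref{lem:ac} and Proposition \ref{prop:b} verify the hypotheses of Proposition \ref{prop:criterion}.
\end{proof}

Choose $n_0\geq13$ such that for every $n\geq n_0$, Theorem \ref{thm:nef} applies with $a=n$.

\begin{thm}
\label{thm:model}
Let $n\geq n_0$.
Then $P=K_{\Fb}-\sum_I(\nu_I-1)\Delta_I$ is semiample and big, and $H^0(kP)=H^0(kK_{\Fb})$ for sufficiently divisible $k$.
The morphism $\Fb\to\F^c$ is an open embedding on $\F$, and its remaining fibers are the images of the cosets of the $J_I$.
\end{thm}
\begin{proof}
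By \eqref{eq:K},
\[P\sim_\Q\L+\Bigl(\M(n)-\sum_I\nu_I\Delta_I\Bigr).\]
The second summand is nef, and $\L$ is the pullback of an ample class on the Baily-Borel compactification.
Hence $P$ is nef and big, and it has positive degree on every curve meeting $\F$.

In the chart at $I$, a non-zero section of $kK_{\Fb}$ is a modular form with an expansion $\vartheta(w)t^j+O(t^{j+1})$, where $j\geq k$ and $\vartheta\neq0$.
The form vanishes to order $km_H$ along each mirror through $I$.
So does $\vartheta$, because these mirrors are defined by equations in $w$ alone.
Thus $j\E_I-k\Theta_I$ is numerically equivalent to an effective divisor on the abelian variety $A_I$, and is therefore nef.
By Lemma \ref{lem:boundary}, $j\geq k\nu_I$.
This proves $H^0(kK_{\Fb})=H^0(kP)$.

The projective variety $\Fb$ has quotient singularities, so it is Kawamata log terminal.
By \cite[Corollary 1.1.2]{BCHM}, the canonical ring of such a variety is finitely generated.
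A nef and big divisor with a finitely generated section ring is semiample \cite[Theorem 2.3.15]{Laz}.
Hence $P$ defines a birational morphism with connected fibers onto the normal variety $\F^c$, which contracts exactly the curves of degree zero on $P$.
These lie in the boundary.
By Lemma \ref{lem:boundary}, they are the images of the curves contained in cosets of the $J_I$.
The finite group acting on $A_I$ permutes these cosets, so their images are the fibers in $\Delta_I$.
The fibers through points of $\F$ are single points, and Zariski's main theorem completes the proof.
\end{proof}

\subsection{Application I: Minimality of the toroidal compactification}
\begin{cor}
\label{cor:minimal}
Let $n\geq n_0$.
Then $K_{\Fb}$ is nef if and only if all $h_I(H)\leq1$, and ample if and only if all $h_I(H)<1$.
\end{cor}
\begin{proof}
The degree of $K_{\Fb}$ on $E_H$ is $(1-h_I(H))\,\E_I\cdot E_H$, so the conditions are necessary.
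If all $h_I(H)\leq1$, then $K_{\Fb}=P$.
If all $h_I(H)<1$, then moreover all $J_I=0$, so $P$ contracts no curve.
\end{proof}

\begin{prop}
\label{prop:example}
Let $L=\langle1\rangle\oplus\langle-1\rangle^{\oplus n}$ with basis $v_0,\dots,v_n$, let $\Gamma=\U(L)$, and let $I$ be spanned by $v_0+v_1$.
Then $\nu_I\geq(n-1)/2$ and $J_I=A_I$.
\end{prop}
\begin{proof}
The operator $S_I$ does not change when $\xi$ is rescaled, so we compute with $\xi=v_0+v_1$.
Let $-D$ be the discriminant of $F$.
Since $\sqrt{-1}\,\ell\in\OO_F$, we have $\ell\geq\sqrt D/2$.
For $2\leq i<j\leq n$ and $\lambda\in\OO_F$, the vector $(v_i-v_j+\lambda\xi)/\sqrt2$ is a root.
Its class thus has $\delta_c\geq4/\sqrt D$.
The sum of the $P_{e_c}$ over these classes has the eigenvalue $(n-1)/2$, so the largest eigenvalue of $S_I$ is at least $(n-1)/2$.
The signed permutations of $v_2,\dots,v_n$ act irreducibly on $I^\perp/I$ and commute with $S_I$.
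Hence $S_I$ is scalar and $J_I=A_I$.
\end{proof}

\subsection{Application II: Kodaira dimension and the canonical model}
\begin{cor}
\label{cor:canonical}
Let $n\geq n_0$, and assume that $\Fb$ has canonical singularities.
This holds if $F\neq\Q(\sqrt{-1}),\Q(\sqrt{-2}),\Q(\sqrt{-3})$.
Then $\F$ is of general type, its canonical model is $\F^c$, and $\F$ is embedded by a pluricanonical system.
\end{cor}
\begin{proof}
For these fields and $n\geq13$, the singularities of $\Fb$ are canonical by \cite[Theorem 4]{Behrens}.
Whenever they are canonical, $\bigoplus_kH^0(kK_{\Fb})$ is the canonical ring of any resolution of $\Fb$.
The assertions now follow from Theorem \ref{thm:model}.
\end{proof}

\end{document}
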